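\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{tikz}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Rationally smooth elements of arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the rationally smooth elements of every Coxeter group. Each one is assembled, by gluing along finite parabolic subgroups, from longest elements, dihedral elements, and three explicit families. It follows that an element is rationally smooth exactly when its Poincar\'e polynomial is a product of cyclotomic polynomials, and that a Coxeter group has finitely many rationally smooth elements exactly when it has no standard parabolic subgroup of affine type $A$.
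\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite. We write $e$ for the identity, $\ell$ for length, $\leq$ for Bruhat order, and $m_{st}$ for the order of $st$. The Poincar\'e polynomial of $w\in W$ is
$$P_w(q)=\sum_{y\leq w}q^{\ell(y)},$$
and $w$ is called \emph{palindromic}, or \emph{rationally smooth}, if $q^{\ell(w)}P_w(q^{-1})=P_w(q)$.

By work of Carrell and Peterson \cite{Ca94} and Elias and Williamson \cite{EW14}, these are the elements whose Kazhdan-Lusztig polynomials are all equal to $1$. When $W$ is the Weyl group of a Kac-Moody group, they index the rationally smooth Schubert varieties. In finite Weyl groups they have been described by pattern avoidance \cite{LS90,Bi98,BP05}, and by fibre bundles and staircase diagrams \cite{RS16,RS17}. Billey and Crites determined them in affine type $A$ \cite{BC12}. Billey and Mitchell treated the affine Grassmannians \cite{BM10}, and certain quotients of $H_4$ are treated in \cite{MOY19}.

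Much less is known outside the finite and affine types. Richmond and Slofstra \cite{RS14} described the palindromic elements of groups avoiding certain rank $3$ parabolic subgroups, by showing that $P_w$ factors along a maximal parabolic subgroup. They later conjectured that such a factorization, called a Grassmannian BP-decomposition, exists in every Coxeter group \cite{RS16}. Gaetz and Gao found a counterexample in type $\tilde C_2$ \cite{GG25}. The problem of describing the palindromic elements of an arbitrary Coxeter group is raised in \cite{RS14} and again in \cite[Question 8.1]{OR24}. We solve it here.

Let $S(w)$, $D_L(w)$ and $D_R(w)$ be the support and the descent sets of $w$. If $C\subseteq S$ generates a finite group, let $w_0(C)$ be its longest element.

\begin{defn}
Suppose that $C=S(w_1)\cap S(w_2)$ is contained in $D_R(w_1)\cap D_L(w_2)$. The \emph{gluing} of $w_1$ and $w_2$ is
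$$w_1\circ w_2:=w_1\,w_0(C)\,w_2.$$
An element $w$ is \emph{prime} if it is not a gluing of two elements whose supports are both smaller than $S(w)$.
\end{defn}

This is the operation by which the blocks of a staircase diagram are multiplied in \cite{RS17}. In Definition \ref{D:basic} we give an explicit list of \emph{basic} elements. It consists of longest elements, dihedral elements, and three families which we call chains, two-coset elements, and spirals. Our main theorem is the following.

\begin{theorem}\label{T:main}
An element of a Coxeter group is palindromic if and only if it can be obtained from basic elements by repeated gluing.
\end{theorem}

The Poincar\'e polynomial of a gluing is determined by those of its factors, so the theorem gives a product formula for $P_w$ whenever $w$ is palindromic. This has the following consequence.

\begin{cor}\label{C:cyclo}
An element $w$ of a Coxeter group is palindromic if and only if $P_w(q)$ is a product of cyclotomic polynomials.
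\end{cor}

We also determine when the set of palindromic elements is finite.

\begin{cor}\label{C:finite}
A Coxeter group has finitely many palindromic elements if and only if it has no standard parabolic subgroup of type $\tilde A_n$, $n\geq 1$.
\end{cor}

For the groups studied in \cite{RS14}, this is Corollary 3.5 of that paper. Type $\tilde A_n$ is singled out in a similar way in \cite{BMT25}, for the smaller class of elements whose Bruhat graphs can be cubulated.

The proof of Theorem \ref{T:main} starts from the fact that rational smoothness is detected on cosets of dihedral reflection subgroups. We use this to show that a prime palindromic element is nearly a product of longest elements of maximal parabolic subgroups. The inversions of a palindromic element span a simplicial cone, and this leaves few possibilities for such a product. No machine computation is needed, even in the exceptional finite types. The only earlier classification of palindromic elements that we use is the rank $3$ case of \cite{RS14}.

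\subsection{Organization}
Section \ref{S:background} collects facts about Bruhat graphs and inversion sets. Section \ref{S:results} lists the basic elements, states the classification of prime palindromic elements, and deduces the results above. In Section \ref{S:prime} we find a sufficient condition for a palindromic element to be a gluing. Section \ref{S:pages} describes the inversion set of a prime palindromic element, and Section \ref{S:proof} proves the classification.

\section{Background and terminology}\label{S:background}

Our general reference is \cite{BB05}. We identify each $J\subseteq S$ with its Coxeter graph, and call $J$ \emph{spherical} if $W_J$ is finite. In that case we put $P_J=P_{w_0(J)}$. The sets of minimal representatives of $W/W_J$ and $W_J\backslash W$ are $W^J$ and ${}^JW$, and the parabolic decompositions of $w$ are $w=w^Jw_J={}_Jw\,{}^Jw$. For $v\in W^J$, let $P_v^J$ be the length generating function of $[e,v]\cap W^J$. We write $[j]=1+q+\cdots+q^{j-1}$. Recall that $[e,uv]=[e,u]\,[e,v]$ when $uv$ is a reduced factorization.

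\begin{prop}[{\cite[Theorem 6.4]{BP05}, \cite[Lemma 2.2]{RS14}}]\label{P:BP}
The following are equivalent: $w_J$ is the maximal element of $[e,w]\cap W_J$; $\;S(w^J)\cap J\subseteq D_L(w_J)$; and $P_w=P^J_{w^J}P_{w_J}$.
\end{prop}

When these conditions hold, $w=w^Jw_J$ is a \emph{BP-decomposition}. We use the same term for the mirror image notion. A gluing $w=w_1\circ w_2$ gives a BP-decomposition with $J=S(w_2)$ and $w_J=w_2$, so
\begin{equation}\label{E:glue}
P_{w_1\circ w_2}=P_{w_1}P_{w_2}/P_C.
\end{equation}

Given $K,J\subseteq S$, let $x$ be the minimal element of $W_KwW_J$, and put $K'=K\cap xJx^{-1}$ and $J'=x^{-1}K'x$. Then $W_K\cap xW_Jx^{-1}=W_{K'}$ (see \cite[Section 2.3]{AB08}), and there is a unique reduced factorization
\begin{equation}\label{E:double}
w=a\,p\,x\,b,\qquad a\in W_K\cap W^{K'},\quad p\in W_{K'},\quad b\in W_J\cap {}^{J'}W.
\end{equation}
Here $w^J=ax$ and ${}^Kw=xb$.

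Put $\chi_m=2\cos(\pi/m)$. Let $V$ be the geometric representation, with basis $\Delta=\{\alpha_s\}$ and form $(\alpha_s,\alpha_t)=-\chi_{m_{st}}$, so that $s_\gamma\xi=\xi-(\xi,\gamma)\gamma$ for each root $\gamma\in\Phi$. We use the usual notation $\Phi^\pm$, $\Delta_J$, $V_J$ and $\Phi_J$. The coefficient of $\alpha_s$ in $\gamma$ is $\gamma[s]$. Nonzero coefficients of positive roots are at least $1$ \cite{Br98}. The inversion set $N(w)=\{\gamma\in\Phi^+ : w\gamma\in\Phi^-\}$ spans $V_{S(w)}$.

The \emph{Bruhat graph} joins $y$ to $ty$ for each reflection $t$, and its edges are directed upward. By \cite{Ca94,EW14}, $w$ is palindromic if and only if the induced graph on $[e,w]$ is regular, necessarily of degree $\ell(w)$.

We need the following results of Dyer \cite{Dy90,Dy91}. A reflection subgroup $W'$ is a Coxeter group with canonical generators. Each coset of $W'$ has a unique minimal element, and multiplication by this element identifies the directed Bruhat graph of $W'$ with the induced graph on the coset. Any two reflections lie in a unique maximal dihedral reflection subgroup, whose roots are all the roots in a $2$-dimensional subspace. We call these subgroups \emph{planes}. If a plane $D$ shares exactly one reflection with $W_J$, then this reflection is a canonical generator of $D$.

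The Bruhat graph of a dihedral group is complete bipartite. A finite nonempty lower set in such a group is either an interval, in which case it is regular, or has two maximal elements of the same length $j$. In the second case, the vertices of length congruent to $j$ modulo $2$ have degree $j$, and the others have degree $j+1$.

The next criterion goes back to Dyer \cite{Dy01}. See \cite{GG26} for related comparisons of degrees, and \cite{BBr03,BP05} for the corollary in finite type. We include a short proof.

\begin{prop}\label{P:ranktwo}
Let $X\subseteq W$ be a finite nonempty lower set. Then $X=[e,w]$ with $w$ palindromic if and only if every nonempty intersection of $X$ with a coset of a plane is a dihedral interval.
\end{prop}

\begin{proof}
Let $\deg_D y$ be the degree of $y$ in $X\cap Dy$. If $y,ty\in X$, then
\begin{equation}\label{E:deg}
\deg y-\deg ty=\sum_{D\ni t}(\deg_D y-\deg_D ty).
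\end{equation}
If all the intersections are intervals, then $X$ is regular by \eqref{E:deg}. Moreover, any two upward edges from a vertex can be continued upward in $X$ to a common vertex. By the diamond lemma, $X$ has a unique maximal element.

Otherwise there are pairs $(D,y)$ such that $X\cap Dy$ is not an interval and $y$ has the larger of the two degrees in it. Choose such a pair with $\ell(y)$ maximal, and let $ty>y$ be a maximal element of $X\cap Dy$. By the choice of $y$, every term in \eqref{E:deg} is nonnegative, and the term for $D$ is positive. So $X$ is not regular.
\end{proof}

Call a reflection subgroup \emph{saturated} if it contains every plane with which it shares two reflections. The subgroup generated by all reflections with roots in a given subspace is saturated, and so are its standard parabolic subgroups. Applying Proposition \ref{P:ranktwo} in both $W$ and $W'$ gives the following.

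\begin{cor}\label{C:pattern}
If $w$ is palindromic and $W'$ is saturated of finite rank, then every nonempty intersection of $[e,w]$ with a coset of $W'$ is the lower interval of a palindromic element of $W'$. In particular, $w_J$ and ${}_Jw$ are palindromic.
\end{cor}

The inversions of $w$ lying in a plane form the inversion set of a dihedral element. They are therefore consecutive roots $\rho_1,\ldots,\rho_j$ of that plane, with $\rho_{i+1}=-s_{\rho_i}\rho_{i-1}$. We call this sequence a \emph{string}, and say that it is \emph{full} if it contains every positive root of the plane. Each interior root of a string is a positive combination of its two neighbours. An inversion $\gamma$ is a \emph{cover root} if $\ell(ws_\gamma)=\ell(w)-1$. A pair of cover roots is \emph{long} if the string containing it has at least three roots. The first two parts of the next lemma are known; compare \cite{Dy94,GG23}.

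\begin{lemma}\label{L:cover}
Let $w$ be palindromic with $|S(w)|=n$.
\begin{enumerate}
\item An inversion is a cover root if and only if it is interior to no string. (This holds for every $w$.)
\item The cover roots form a basis of $V_{S(w)}$, and every inversion is a nonnegative combination of them.
\item The coefficient of $q^2$ in $P_w$ is $\binom n2$ plus the number of long pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Counting downward edges plane by plane, we see that $\ell(w)-\ell(ws_\gamma)-1$ is the sum of the corresponding numbers for the planes containing $s_\gamma$. This proves (1). Hence the extreme rays of the cone spanned by $N(w)$ are cover roots. There are $n$ cover roots because $w$ is palindromic, and (2) follows.

For (3) we count the elements of length $\ell(w)-2$ in $[e,w]$. Each lies below exactly two elements $ws_\beta$, $ws_{\beta'}$ of length $\ell(w)-1$, and belongs to $wD$, where $D$ is the plane of $\beta$ and $\beta'$ \cite[Lemma 3.1]{Dy91}. The dihedral interval $[e,w]\cap wD$ has two elements of corank $2$ if the pair is long, and one otherwise. It remains to see that these have length $\ell(w)-2$. Choose a linear form which vanishes on $\beta,\beta'$ and is positive on the other cover roots. The set $N(ws_\beta)$ is obtained from $N(w)\setminus\{\beta\}$ by applying $s_\beta$ to some of its elements. So the form is nonnegative on $N(ws_\beta)$ and vanishes there only on roots of $D$. By (1), the ends of the string of $ws_\beta$ in $D$ are cover roots of $ws_\beta$, as required.
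\end{proof}

\section{The classification theorem}\label{S:results}

\begin{defn}\label{D:basic}
Let $w\in W$. Replace $S$ by $S(w)$, and put $n=|S|$. We say that $w$ is \emph{basic} if $w$ or $w^{-1}$ is one of the following.
\begin{enumerate}
\item The longest element $w_0(S)$, or any element if $n\leq 2$.
\smallskip
\item A \emph{chain}. Here $S$ is a path $s_1,\ldots,s_n$ with $n\geq3$, and $J=S\setminus\{s_1\}$ is spherical. Put $m=m_{s_{n-1}s_n}$. The element is $v\,w_0(J)$, where
\begin{align*}
v&=\underbrace{\cdots s_ns_{n-1}s_ns_{n-1}}_{l}\,s_{n-2}\cdots s_1&&(2\leq l<m),\quad\text{or}\\
v&=s_is_{i+1}\cdots s_ns_{n-1}\cdots s_1&&(2\leq i<n,\ m\geq4).
\end{align*}
\item A \emph{two-coset element}. Here $S$ contains an induced path $c_1,\ldots,c_d$ with $d\geq2$, such that $K=S\setminus\{c_1\}$ and $J=S\setminus\{c_d\}$ are spherical. The element is the longest in $W_K\,c_1\cdots c_d\,W_J$, and $S$ is one of the following graphs (see Figure \ref{F:graphs}).
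\begin{enumerate}
\item The path has labels $3$. The other vertices form a path $z_1,\ldots,z_f$ of type $A_f$ with $f\geq 1$, of type $I_2(m)$, or of type $B_f$ with the label $4$ on its last edge. The only further edges are $c_1z_1$ and $c_dz_1$, with any labels $\geq3$.
\item The path has labels $3$ and $d=3$. There is one other vertex $z$, joined only to $c_2$, with label $m\in\{4,5\}$.
\item The path is all of $S$ and $d\geq3$. Its first label is at least $5$ and its other labels are $3$.
\end{enumerate}
\smallskip
\item A \emph{spiral}. Here $S$ is a cycle $s_1,\ldots,s_n$ with $n\geq3$ and all labels $3$. The element is $s_{j(n-1)}\cdots s_2s_1\,w_0(J)$, where $J=S\setminus\{s_1\}$, $j\geq2$, and indices are read modulo $n$.
\end{enumerate}
\end{defn}

\begin{figure}[h]
\begin{tikzpicture}[scale=.85]
\node (a1) at (0,1) {$c_1$}; \node (ad) at (0,-1) {$c_d$};
\node (z1) at (1.4,0) {$z_1$}; \node (zf) at (3.2,0) {$z_f$};
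\draw[thick,dashed] (a1)--(ad); \draw[thick,dashed] (z1)--(zf);
\draw[thick] (a1)--(z1)--(ad);
\node (b1) at (5,-.6) {$c_1$}; \node (b2) at (6.3,-.6) {$c_2$};
\node (b3) at (7.6,-.6) {$c_3$}; \node (z) at (6.3,.9) {$z$};
\draw[thick] (b1)--(b2)--(b3); \draw[thick] (b2)--node[right]{\small $4,5$}(z);
\node (c1) at (9.3,0) {$c_1$}; \node (c2) at (11,0) {$c_2$}; \node (cd) at (12.8,0) {$c_d$};
\draw[thick] (c1)--node[above]{\small $\geq5$}(c2); \draw[thick,dashed] (c2)--(cd);
\end{tikzpicture}
\caption{The graphs of types (3a), (3b) and (3c).}\label{F:graphs}
\end{figure}

The families overlap slightly. The spirals come from \cite{Mi86}, and type (3b) with $m=4$ is the exceptional element of $\tilde B_3$ found in \cite{BM10}. The two-coset elements are reminiscent of the horospherical varieties of \cite{Pa09}. Most of the paper is devoted to the following theorem.

\begin{theorem}\label{T:prime}
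Every prime palindromic element is basic.
\end{theorem}

For the converse direction of Theorem \ref{T:main}, we compute Poincar\'e polynomials.

\begin{lemma}\label{L:poly}
If $w$ is basic of type (2), (3) or (4), then $P_w$ is respectively
$$[\ell(v)+1]\,P_J,\qquad \frac{P_KP_J}{P_{K\cap J}}\cdot\frac{[d+g]}{[d]},\qquad P_J\prod_{i=1}^{j}\frac{[n-1+i]}{[i]}.$$
Here $g$ is the index of $\langle z_2,\ldots,z_f\rangle$ in $\langle z_1,\ldots,z_f\rangle$ in type (3a), $g=m$ in type (3b), and $g=d$ in type (3c).
\end{lemma}

\begin{proof}
In type (2), deleting any letter but the first from a suffix of $v$ gives a word which is not reduced or not in $W^J$. Hence $[e,v]\cap W^J$ is the chain of suffixes of $v$. Type (4) is Mitchell's computation \cite{Mi86}; see also \cite{BM10}.

In type (3), put $x=c_1\cdots c_d$. Every proper subword of $x$ lies in $W_KW_J$, so $[e,w]=W_KW_J\sqcup W_KxW_J$ and
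\begin{equation}\label{E:twocoset}
P_w=\frac{P_KP_J}{P_{K\cap J}}\cdot\frac{[d]+q^dQ}{[d]},\qquad\text{where}\quad Q=\frac{[d]\,P_{K\cap J}}{P_{K'}}.
\end{equation}
The set $K'=K\cap xJx^{-1}$ is obtained from $K$ by deleting $z_1$, $z$ or $c_2$ in the three cases. In each case $Q=[g]$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:main} and its corollaries}
If $w_1\circ w_2$ is palindromic, then so are $w_1$ and $w_2$, by Corollary \ref{C:pattern}. Theorem \ref{T:prime} and induction on $|S(w)|$ now show that every palindromic element is obtained from basic elements by gluing. For an element obtained in this way, Lemma \ref{L:poly} and Equation \eqref{E:glue} show that $P_w$ is a ratio of products of $q$-integers. It is therefore a product of cyclotomic polynomials. Any such product with $P_w(1)\neq0$ is palindromic. This proves Theorem \ref{T:main} and Corollary \ref{C:cyclo}.

A subgroup of type $\tilde A_n$ contains infinitely many dihedral elements or spirals. If there is no such subgroup, then there are finitely many basic elements. By induction on $|I|$, there are then finitely many palindromic elements with any given support $I$. This proves Corollary \ref{C:finite}.\hfill$\Box$

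\subsection{Examples}

\begin{example}
Let $S$ be a triangle $c_1,c_2,z_1$ with a fourth vertex $z_2$ joined to $z_1$, and with all labels $3$. The element
$$w=z_1c_2z_2z_1\,c_1c_2\,w_0(\{c_1,z_1,z_2\})$$
has type (3a), and $P_w=[3][4]^2[5]$. It is prime by Lemma \ref{L:isprime} below. Thus longest elements and spirals do not suffice even when $W$ is simply laced.
\end{example}

\begin{example}
The compact hyperbolic group whose graph is a path with labels $5,3,3,3$ has an element of type (3c) and length $69$, with $P_w=[2][10][12][20][30]$.
\end{example}

\begin{example}
Let $S$ be the path $t,s,r,s',t'$ with all labels $4$. The chains $w_1=w_0(\{r,s\})\,tsr$ and $w_2=rs't'\,w_0(\{r,s'\})$ can be glued along $\{r\}$, giving an element $w$ with $P_w=[2][4]^4$. One checks with Proposition \ref{P:BP} that neither $w$ nor $w^{-1}$ has a BP-decomposition with $|J|=4$. So the conjecture of \cite{RS16} cannot be repaired by allowing inverses.
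\end{example}

\section{Double cosets and prime elements}\label{S:prime}

The following lemma is the source of all our gluings.

\begin{lemma}\label{L:key}
Let $w$ be palindromic, and write $w=apxb$ as in \eqref{E:double}. If $J'\subseteq S(b)$, then $S(a)\cap K'\subseteq D_L(p)$.
\end{lemma}

\begin{proof}
Put $u=ap$ and $\Omega=[e,w]\cap W_KxW_J$. This is an upper set of $[e,w]$. Deleting letters of $x$ from a product $gxh$ takes it out of the double coset. Hence $\Omega=[e,u]\,x\,[e,b]$, and two adjacent vertices of $\Omega$ lie in a common coset $W_Ky$ or $yW_J$. For $g\leq u$, put
$$F(g)=\{h\in W_J: gxh\leq w\},\qquad G(g)=\{y\in W_{J'}: gxyx^{-1}\leq u\}.$$
Then $F(g)=G(g)\,[e,b]$. Call an edge $\{h,th\}$ of $W_J$ \emph{outer} if $t\notin W_{J'}$. Outer edges are preserved by right translation, and by left translation by $W_{J'}$.

We first show that $F(g)$ is connected by outer edges. If $b'<b'c$ are consecutive prefixes of $b$, then $[e,b'c]=[e,b']\cup[e,b']c$, and the edge $\{b',b'c\}$ is outer because $b'c\in{}^{J'}W$. By induction, $[e,b]$ is connected by outer edges, and so is $y[e,b]$ for $y\in W_{J'}$. The set $G(g)$ is a left translate of a lower set of $W_{J'}$, so it is connected under right multiplication by elements $c\in J'$. Since $c\leq b$, the sets $y[e,b]$ and $yc[e,b]$ meet. The assertion follows.

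Next, suppose that $g,gc\leq u$ with $c\in K\setminus K'$. We claim that $F(g)=F(gc)$. Both sets contain $e$. So it suffices to show that if $\{h,th\}$ is an outer edge of $F(g)$ and $h\in F(gc)$, then $th\in F(gc)$. Put
$$\xi=gxh,\qquad \sigma=gcg^{-1},\qquad \tau=(gx)t(gx)^{-1}.$$
Then $\xi,\sigma\xi,\tau\xi\in\Omega$, and we must show that $\sigma\tau\xi\in\Omega$. We have $\tau\notin W_K$ and $\sigma\notin \xi W_J\xi^{-1}$. So if $D$ is the plane containing $\sigma$ and $\tau$, then $\sigma$ is the only reflection of $D$ in $W_K$, and $\tau$ is the only one in $\xi W_J\xi^{-1}$. Hence the neighbours of $y\xi$ in $\Omega\cap D\xi$ are among $\sigma y\xi$ and $y\tau\xi$. As the graph on $D\xi$ is complete bipartite,
$$\Omega\cap D\xi\subseteq\{\xi,\sigma\xi,\tau\xi,\sigma\tau\xi\}.$$
If $\sigma\tau\xi$ is missing, then $\Omega\cap D\xi$ is an upper set of size three in the dihedral interval $[e,w]\cap D\xi$, and its top element must be $\xi$. But then the canonical generator $\sigma$ is a left descent of the top element, so the interval is stable under $\sigma$. This contradiction proves the claim.

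If $c\in K'$, then $F(gc)$ is a translate of $F(g)$. Thus $|F(g)|$ is constant on $[e,u]$. Now $F(a)=[e,x^{-1}pxb]$ is contained in $F(e)$, so these sets are equal. If some $c\in S(a)\cap K'$ had $cp>p$, then $cp\leq u$, and $x^{-1}cpxb$ would be an element of $F(e)$ too long to lie in $F(a)$.
\end{proof}

\begin{cor}\label{C:full}
Let $w$ be prime and palindromic with $S(w)=S$. Then $S({}^Kw)=S(w^K)=S$ for every $K\subsetneq S$. Consequently:
\begin{enumerate}
\item $S$ is connected, and $cc'\leq w$ for all $c,c'\in S$.
\item If $K\neq S$ and $w={}_Kw\,{}^Kw$ is a BP-decomposition, then $K\subseteq D_L(w)$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $J=S({}^Kw)$ in Lemma \ref{L:key}, so that $x=e$ and $b={}^Kw$. Then $C=S(a)\cap J$ lies in $D_L(p)$, and $w=(aw_0(C))\circ(pb)$. The factors have supports $S(a)\subseteq K$ and $J$, so $J=S$. The statement for $w^K$ is symmetric. For (1), take $K=S\setminus\{c\}$: then ${}^Kw$ has full support and unique left descent $c$. Part (2) follows from Proposition \ref{P:BP}.
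\end{proof}

\begin{lemma}\label{L:isprime}
If $J=S\setminus\{s\}$ is spherical and $v\in W^J$ has $S(v)=S$, then $vw_0(J)$ is prime.
\end{lemma}

\begin{proof}
Otherwise there are $c\neq c'$ such that every element below $vw_0(J)$ has a reduced word in which each $c'$ precedes each $c$. In a reduced word for $v$, every letter but the last is followed somewhere by a letter adjacent to it in $S$. So this word contains a walk from $c$ to $s$ as a subword, and the walk can be continued to $c'$ inside a word for $w_0(J)$. Erasing loops gives a path from $c$ to $c'$. Its product lies below $vw_0(J)$ and has a unique reduced word, a contradiction.
\end{proof}

\section{Inversion sets of prime elements}\label{S:pages}

We begin with a case of the factorization theorem of Deodhar \cite{De82} and Brink and Howlett \cite{BH99}. Fix distinct $s,z\in S$, and put $J=S\setminus\{s\}$ and $J'=J\setminus\{z\}$. The \emph{slope} of $\gamma\in\Phi^+\setminus\Phi_J$ is $\gamma[z]/\gamma[s]$.

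\begin{lemma}\label{L:BH}
Suppose that $J'$ is spherical, $D_R(y)=\{s\}$ and $y\Delta_{J'}\subseteq\Delta$. Then there are $t_0,\ldots,t_{k+1}\in S$, with $t_k=z$ and $t_{k+1}=s$, such that the following hold, where $S_i=S\setminus\{t_i\}$.
\begin{enumerate}
\item For $1\leq i\leq k$, the set $S_i$ is spherical and $t_{i-1}=w_0(S_i)\,t_{i+1}\,w_0(S_i)$.
\item There is a reduced factorization $y=\nu_1\cdots\nu_k$ with $\nu_i=w_0(S_i)\,w_0(S_i\cap S_{i+1})$.
\item Put $y_i=\nu_{i+1}\cdots\nu_k$ and $\Pi_i=y_i^{-1}N(\nu_i)$, so that $N(y)=\Pi_1\sqcup\cdots\sqcup\Pi_k$. Then $\Pi_k,\Pi_{k-1},\ldots$ are the sets of all positive roots with the smallest slope, the second smallest slope, and so on.
\end{enumerate}
\end{lemma}

\begin{proof}
The root $y\alpha_s$ has a negative coefficient at a simple root outside $y\Delta_{J'}$. So every root of $\Phi^+_{S_k}\setminus\Phi_{J'}$ is an inversion of $y$. Thus $S_k$ is spherical and $y_{S_k}=\nu_k$. Unless it is $e$, the element $y^{S_k}$ satisfies the hypotheses with $(t_k,t_{k-1})$ in place of $(s,z)$. This proves (1) and (2). The form $\gamma\mapsto(y_i\gamma)[t_i]$ vanishes on $V_{J'}$. Since $y_i\in{}^{S_i}W$, the roots of $\Phi^+\setminus\Phi_{J'}$ on which it is negative are those of $N(y_i)$, and the roots on which it vanishes are those of $\Pi_i$. This proves (3).
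\end{proof}

\emph{For the rest of the paper, $w$ is prime and palindromic, $S(w)=S$, and $n=|S|\geq3$.} For $r,s\in S$, put $K=S\setminus\{r\}$ and $J=S\setminus\{s\}$, and write $w=apxb$ as in \eqref{E:double}. We fix $r$ and $s$ so that $\ell(x)$ is as small as possible, and put $v=w^J=ax$.

\begin{prop}\label{P:normal}
We have $S(a)=K$, $S(b)=J$, $|K'|=n-2$, $x\neq e$ and $p=w_0(K')$. The graphs $K$ and $J$ are connected, and ${}_Kw$ and $w_J$ are prime.
\end{prop}

\begin{proof}
By Corollary \ref{C:full}, $S(ax)=S$, so $x\neq e$. Suppose that at least two generators lie outside $S(a)$. Let $r'$ be the one whose first occurrence in a reduced word for $x$ comes last. Then $W_{S\setminus\{r'\}}wW_J$ contains a proper suffix of $x$, contrary to our choice. So $S(a)=K$, and likewise $S(b)=J$.

The hyperplanes $V_J$ and $w^{-1}V_K$ cut out faces of the simplicial cone spanned by $N(w)$. These faces are copies of the cones of $w_J$ and ${}_Kw$, so each contains $n-1$ of the $n$ cover roots. Hence $\Phi_J\cap w^{-1}\Phi_K=w_J^{-1}\Phi_{J'}$ has rank at least $n-2$. As $a\neq e$, we have $K'\neq K$, so $|K'|=n-2$. Lemma \ref{L:key} gives $p=w_0(K')$. The last assertions follow from Lemma \ref{L:isprime} and Corollary \ref{C:full}.
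\end{proof}

Write $J=J'\cup\{z\}$ and apply Lemma \ref{L:BH} to $x$. We get $x=\nu_1\cdots\nu_k$, with $S_0=K$ and $S_{k+1}=J$. Replacing $w$ by $w^{-1}$ reverses the sequence $t_0,\ldots,t_{k+1}$. It is convenient to translate $N(w)$ to
$$M=w_JN(w)=N(v)\sqcup-N(w_J^{-1})=\Pi_0\sqcup\Pi_1\sqcup\cdots\sqcup\Pi_{k+1}\sqcup\Phi_{J'}^-,$$
where $\Pi_0=x^{-1}N(a)$ and $\Pi_{k+1}\subseteq\Phi_J^-\setminus\Phi_{J'}$. We transfer strings and cover roots to $M$. The cover roots are the roots of $-\Delta_{J'}$, one root $\beta_0\in\Pi_0$, and one root $\beta_{k+1}\in\Pi_{k+1}$.

We call the sets $\Pi_i$ \emph{pages}, and call $\Pi_1,\ldots,\Pi_k$ \emph{inner}. The \emph{type} of $\Pi_i$ is the graph $S_i$ with marked vertex $t_{i+1}$ or $t_{i-1}$. For inner pages the two choices are isomorphic. Define
$$\gamma_i=w_0(J')\,y_i^{-1}\alpha_{t_{i+1}}\quad(0\leq i\leq k),\qquad \gamma_{k+1}=-\alpha_z.$$
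These roots are \emph{dominant}, meaning that they pair nonnegatively with $\Delta_{J'}$. For an inner page, $\Pi_i\cup\Phi^-_{J'}=w_0(J')y_i^{-1}\Phi^+_{S_i}$ is the intersection of $M$ with a hyperplane, and $\gamma_i$ is an extreme ray of this set.

The form is positive definite on $V_{J'}$, so we can write $\gamma=\lambda(\gamma)+\bar\gamma$ with $\lambda(\gamma)\in V_{J'}$ and $\bar\gamma\in V_{J'}^\perp$. The vector $\bar\gamma$ is determined by the coordinates $(\gamma[s],\gamma[z])$. The \emph{width} of $\Pi_i$ is $\eta_i=|\lambda(\gamma_i)|$. It is the length of the projection of the marked simple root to the span of the other simple roots of $S_i$, so it depends only on the type. Modulo $V_{S_i\cap S_{i+1}}$, the element $y_i$ sends $\gamma_{i-1},\gamma_i,\gamma_{i+1}$ to $w_0(S_i)\alpha_{t_i}$, $\alpha_{t_{i+1}}$, $-\alpha_{t_i}$. Therefore
\begin{equation}\label{E:rec}
\bar\gamma_{i-1}+\bar\gamma_{i+1}=\kappa_i\bar\gamma_i,\qquad\text{where}\quad\kappa_i=(w_0(S_i)\alpha_{t_i})[t_{i+1}].
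\end{equation}
The recurrence starts from the coordinates $(0,-1)$ of $\gamma_{k+1}$ and $(1,0)$ of $\gamma_k$.

Let $\epsilon=1$ if the pair $\{\beta_0,\beta_{k+1}\}$ is long, and $\epsilon=0$ otherwise. Write $\deg_I$ for degree in the graph $I$.

\begin{lemma}\label{L:eps}
We have $\deg_S s=\deg_K t_1+\epsilon$ and $\deg_S r=\deg_J z+\epsilon$. In particular, if $S$ is a tree, then $\epsilon=0$ and $z$ is a leaf of $J$.
\end{lemma}

\begin{proof}
Let $E(I)$ be the number of edges of $I$. By Corollary \ref{C:full}(1) and Lemma \ref{L:cover}(3), a prime palindromic element with support $I$ has $E(I)$ long pairs. The same is true of $w_0(I)$. Every pair of cover roots other than $\{\beta_0,\beta_{k+1}\}$ comes from ${}_Kw$ or $w_J$. Hence $E(S)=E(K)+E(J)-E(K')+\epsilon$, which gives both formulas. If $S$ is a tree, then $r$ is a leaf since $K$ is connected, while $\deg_Jz\geq1$.
\end{proof}

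\begin{lemma}\label{L:convex}
Suppose that $W$ is infinite and that $K$ and $J$ are spherical. Then $\eta_i\leq\max(\eta_0,\eta_{k+1})$ for every inner page. If equality holds for some inner page, then $\epsilon=1$ and $W$ has type $\tilde A_{n-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:cover}, $\gamma_i+\psi=\theta\beta_0+\theta'\beta_{k+1}$, where $\theta,\theta'>0$ and $\psi$ is a nonnegative combination of $\Delta_{J'}$. For $j=0,k+1$, the vector $\bar\beta_j$ is a multiple of $\bar\gamma_j$ by a root coefficient, which is at least $1$. So $|\lambda(\beta_j)|\leq\eta_j$. Since $\gamma_i$ is dominant,
\begin{equation}\label{E:convex}
\eta_i\leq|\lambda(\gamma_i)+\psi|\leq\theta\eta_0+\theta'\eta_{k+1},
\end{equation}
and the first inequality is strict unless $\psi=0$.

The form on the $2$-dimensional space $V_{J'}^\perp$ is not positive definite. Its vectors of positive norm make up two convex cones, on each of which the reverse triangle inequality holds. Every $\bar\gamma_j$ has positive norm because $S_j$ is spherical. Dominant vectors of $V_{J'}$ pair nonnegatively, and distinct simple roots pair nonpositively. Applying this to $y_j^{-1}\alpha_{t_j}$ and $y_j^{-1}\alpha_{t_{j+1}}$ gives $(\bar\gamma_j,\bar\gamma_{j+1})\geq0$. So all the $\bar\gamma_j$ lie in the same cone. With $\eta=\max(\eta_0,\eta_{k+1})>0$, we obtain
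$$\sqrt{2-\eta_i^2}=|\bar\gamma_i|\geq\theta|\bar\beta_0|+\theta'|\bar\beta_{k+1}|\geq(\theta+\theta')\sqrt{2-\eta^2}.$$
If $\eta_i\geq\eta$, then $\theta+\theta'\geq1$ by \eqref{E:convex}, and all these inequalities are equalities. Then $\eta_i=\eta$ and $\psi=0$, so $\epsilon=1$. Also the form on $V_{J'}^\perp$ is degenerate, so $W$ is affine. By Lemma \ref{L:eps}, $S$ is not a tree, so the type is $\tilde A_{n-1}$.
\end{proof}

\begin{lemma}\label{L:slope}
There is $\delta\in\Phi_J^+\setminus\Phi_{J'}$ with $s_{\gamma_k}\delta\in N(v)$. The slope of $s_{\gamma_k}\delta$ is at least $1/|(\gamma_k,\alpha_z)|$.
\end{lemma}

\begin{proof}
The root $\gamma_k$ is not a cover root, so it is interior to a string. This string is not contained in $V_{S_k}$, so one neighbour of $\gamma_k$ has negative coefficient at $\alpha_z$. That neighbour is a root $-\delta\in\Pi_{k+1}$, and the other is $s_{\gamma_k}\delta$. The slope is $\delta[z]/|(\gamma_k,\delta)|$, and $0>(\gamma_k,\delta)\geq\delta[z]\,(\gamma_k,\alpha_z)$ by dominance.
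\end{proof}

\begin{lemma}\label{L:odd}
Suppose that $S$ is a path with three vertices, $W$ is infinite, and $K$ and $J$ are spherical. Then neither $S_1$ nor $S_k$ has type $I_2(m)$ with $m\geq5$ odd.
\end{lemma}

\begin{proof}
By symmetry, suppose that $S_k$ does, and let $J$ have type $I_2(m')$. As far as they exist, the graphs $S_{k+1},S_k,\ldots,S_{k-3}$ have labels $m',m,2,m,m'$. Width increases with the label, so Lemma \ref{L:convex} gives $m'>m$ and $k\leq3$. In \eqref{E:rec} we have $\kappa_{k-1}=\chi_{m'}$ and $\kappa_k=\kappa_{k-2}=\kappa$, where $\kappa=\chi_{m'}/(2-\chi_m)$. So the reciprocals of the nonzero slopes in $N(v)$ are among
$$\kappa,\qquad\kappa-\frac1{\chi_{m'}},\qquad\kappa-\frac1{\chi_{m'}-1/\kappa}.$$
These all exceed $\kappa-1$, since $\chi_{m'}\geq\sqrt3$ and $\kappa>4$. On the other hand, $|(\gamma_k,\alpha_z)|=\chi_m\chi_{m'}$, and
$$\kappa-\chi_m\chi_{m'}=\chi_{m'}\frac{(\chi_m-1)^2}{2-\chi_m}\geq\chi_{m'}>1.$$
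This contradicts Lemma \ref{L:slope}.
\end{proof}

\section{Proof of Theorem \ref{T:prime}}\label{S:proof}

We argue by induction on $n$, the case $n\leq2$ being trivial. We keep the notation of Section \ref{S:pages} and assume that $w$ is not a longest element.

If $S$ is a triangle, then \cite[Theorem 3.1]{RS14} applies to $w^{-1}$. It says that $w=vw_J$ is a BP-decomposition, so that $w_J=w_0(J)$, and that $v$ has one of three forms. The first gives type (3a) with $d=2$ and $f=1$. The second is not palindromic, by \cite[Lemma 3.2]{RS14}, and the third gives a spiral. We may therefore assume that $S$ is not a triangle.

There are three steps. We first show that $w$ is a chain unless ${}_Kw$ and $w_J$ are both longest elements. When they are, we determine $\nu_1$ and $\nu_k$. Finally, we bound $k$. Chains will be recognized by the following lemma.

\begin{lemma}\label{L:chain}
Suppose that $J$ is spherical, that $y\in W_J\cap W^{J'}$ has support $J$, and that $[e,y]\cap W^{J'}$ is totally ordered. Then $J$ is a path ending at $z$. If moreover $z$ is the only neighbour of $s$, then $ys\,w_0(J)$ is a chain.
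\end{lemma}

\begin{proof}
For each $c\in J$, the product along the path from $c$ to $z$ lies in $[e,y]\cap W^{J'}$. So $J$ is a path $z=s_2,\ldots,s_n$. The element $y$ has a unique reduced word, and every element of $[e,y]\cap W^{J'}$ is a suffix of it. Read from the right, this word is a walk beginning with $s_2,\ldots,s_n$. It admits no braid move, so it can reverse only along an edge with label at least $4$, and $J$ has at most one such edge. Thus the walk alternates along the last edge for $l<m_{s_{n-1}s_n}$ letters, and then possibly runs back towards $s_2$. If it runs back and $l>3$, then $s_{n-2}s_{n-1}s_ns_{n-1}\cdots s_2$ lies in $[e,y]\cap W^{J'}$ without being a suffix. So $ys$ is one of the words in Definition \ref{D:basic}(2).
\end{proof}

For the first step, suppose that $w_J=w_0(J')b$ is not a longest element. Then $D_L(w_J)=J'$. Put $U=[e,w_J]$ and $\cO=W_J/W_{J'}$. We denote points of $\cO$ by representatives, and let $Y\subseteq\cO$ be the image of $U^{-1}$. Thus $h\in gU$ if and only if $g\in hY$.

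Distinct points $g\in\cO$ give distinct translates $gU$. To see this, let $\rho\in V^*$ take the value $1$ on $\Delta$. Cancelling the pairs $\{h,ch\}\subseteq U$, we find that $\sum_{h\in U}h\rho$ vanishes on $\alpha_c$ for $c\in J'$ and is positive on $\alpha_z$. So its stabilizer in $W_J$ is $W_{J'}$.

For $y\in W$, put $F(y)=\{h\in W_J: yh\leq w\}$. If $y\in[e,v]\cap W^J$, then
$$F(y)=\bigcup_{g\in Z_y}gU,\qquad\text{where}\quad Z_y=\{gW_{J'}:g\in W_J,\ yg\leq v\}.$$
The set $Z_y$ is a lower set of $\cO$, and it grows as $y$ decreases. Call $y$ \emph{special} if $|Z_y|>1$. If $\delta\in\Phi_J^+\setminus\Phi_{J'}$ and both $\gamma$ and $s_\gamma\delta$ lie in $N(v)$, then $\delta$ is an inversion of $(vs_\gamma)_J$, so $(vs_\gamma)^J$ is special. In particular, special elements exist by Lemma \ref{L:slope}.

\begin{lemma}\label{L:special}
The set $Y$ is totally ordered. If $y$ is special, then $Z_y=\cO$, so $J$ is spherical, and $\ell(yw_0(J))\leq\ell(w)-3$.
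\end{lemma}

\begin{proof}
We may assume that $y$ is a maximal special element. Put $Z=Z_y$. For $y'\in W$, $h\in W_J$ and a reflection $\tau\notin W_J$, the direction of the edge $\{y'h,y'\tau h\}$ does not depend on $h$. We call such edges \emph{horizontal}. If $y'\tau>y'$, then $F(y'\tau)\subseteq F(y')$. If $y'W_J$ is strictly above $yW_J$, then $F(y')$ is empty or a translate of $U$.

Let $\cT$ be the set of reflections $\tau\notin W_J$ with $y\tau>y$ and $F(y\tau)\neq\emptyset$. For $\tau\in\cT$ we have $F(y\tau)=\zeta(\tau)U$ for a unique $\zeta(\tau)\in\cO$. It is represented by the element $g$ with $y\tau g\in W^J$. Since $yg<y\tau g\leq v$, we have $\zeta(\tau)\in Z$. Let $\mu(g)$ be the number of $\tau\in\cT$ with $\zeta(\tau)=g$. We make three observations.

\smallskip
(a) \emph{For $h\in F(y)$, the sum $\sum_{g\in hY}\mu(g)$ equals $\ell(w)-\ell(y)-\ell(\max F(y))>0$.} Indeed, the sum counts the upward horizontal edges at $yh$. There are $\ell(y)$ downward horizontal edges, and both $[e,w]$ and $F(y)$ are regular.

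\smallskip
(b) \emph{Let $\tau,\tau'\in\cT$ lie in a plane $D$. Let $D_0$ be generated by the reflections of $D$ in $W_J$, so that $|D_0|\leq2$. If $F(y\tau)$ and $F(y\tau')$ both meet $D_0h$, then $\zeta(\tau')\in D_0\zeta(\tau)$.} To see this, follow upward paths from the two resulting vertices to the top of the interval $[e,w]\cap yDh$. Along a horizontal edge from $yo_1h$ to $yo_2h$ we have $F(yo_2)\subseteq F(yo_1)$, with equality because both are translates of $U$. Along any other edge the set is multiplied by an element of $D_0$.

\smallskip
(c) \emph{Let $\sigma\in W_J$ be a reflection. If $h,\sigma h\in F(y)$, $g\in hY$ and $\sigma g\notin hY$, then $\mu(g)=\mu(\sigma g)$.} The planes $D\ni\sigma$ not contained in $W_J$ partition $\cT$. In $[e,w]\cap yDh$, the vertices $yh$ and $y\sigma h$ have the same degree and the same number of downward horizontal edges. So as many $\tau\in\cT\cap D$ have $\zeta(\tau)\in hY$ as have $\zeta(\tau)\in\sigma hY$. By (b), all these points $\zeta(\tau)$ lie in one orbit of $\sigma$. If this orbit is $\{g,\sigma g\}$, then the two numbers are the contributions of $D$ to $\mu(g)$ and $\mu(\sigma g)$. Otherwise both contributions vanish.

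\smallskip
If $g\neq\sigma g$ both lie in $Z$, then (c) applies to any $h\in gU\setminus\sigma gU$. Hence $\mu$ is a positive constant on $Z$. By (b), any two points of $Z\cap Y$ now differ by a reflection, so $Z\cap Y$ is totally ordered.

For $c\in J'$, call $A\subseteq\cO$ \emph{$c$-closed} if $g,gz\in A$ implies $gcz\in A$ for all $g\in W_J$. This is automatic when $c$ commutes with $z$. Suppose that $z\in I\subseteq J$, that $e,z\in A$, and that $A$ is $c$-closed for all $c\in I\setminus\{z\}$. Then $\{g:g,gz\in A\}$ is stable under right multiplication by $I$, so $A$ contains the image of $W_I$.

Since $Y\neq\cO$, there are a neighbour $c$ of $z$ and an element $g_0$ with $g_0,g_0z\in Y$ and $g_0cz\notin Y$. Given $g,gz\in Z$, apply (c) to the point $gz$, with $h=gg_0^{-1}$ and $\sigma=gcg^{-1}$. We get $gcz\in Z$. So $Z$ is $c$-closed, and $cz\in Z\cap Y$. Let $I$ be the union of the supports of the minimal representatives of $Z$. If $I$ contained another neighbour $c'$ of $z$, then $cz$ and $c'z$ would be incomparable points of $Z\cap Y$. Hence $Z$ is the image of $W_I$.

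Now $|Z\cap hY|=|W_Ih\cap U|/|W_{I\setminus\{z\}}|$. By (a), all nonempty sets $W_Ih\cap U$ have the same size. Comparing $h=e$ with $h=w_J$, we see that the left parabolic decomposition of $w_J$ with respect to $I$ is a BP-decomposition. As $w_J$ is prime and $z\notin D_L(w_J)$, Corollary \ref{C:full} gives $I=J$. Thus $Z=\cO$ and $Y$ is totally ordered. The sum in (a) is at least $|Y|\geq n\geq3$.
\end{proof}

\begin{prop}\label{P:stepone}
If $w_J$ or ${}_Kw$ is not a longest element, then $w$ is a chain.
\end{prop}

\begin{proof}
By symmetry, assume this for $w_J$. By Lemmas \ref{L:special} and \ref{L:chain}, $J$ is a spherical path ending at $z$. It has a label at least $4$ because $Y\neq\cO$. The set $K$ is also spherical: either ${}_Kw=w_0(K)$, or Lemma \ref{L:special} applies to $w^{-1}$.

The set $M'=M\setminus\Pi_{k+1}$ is the translated inversion set of $vw_0(J')$. Put $\delta_0=w_0(J')\alpha_z$. We claim that \emph{if a root $\gamma$ of an inner page is interior to no string of $M'$, then $(\gamma,\delta_0)<0$.} Since $\gamma$ is interior to a string of $M$, it has a neighbour $-\delta\in\Pi_{k+1}$ with $s_\gamma\delta\in N(v)$. So $y=(vs_\gamma)^J$ is special, and
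$$vs_\gamma w_0(J')\leq yw_0(J)<vw_0(J').$$
The outer terms differ in length by one, so the first relation is an equality. Hence $vs_\gamma\delta_0=v\delta_0-(\delta_0,\gamma)v\gamma$ is negative. As $v\delta_0$ is positive and $v\gamma$ is negative, the claim follows.

The claim applies to $\gamma_k=w_0(J')\alpha_s$, and shows that $s$ is adjacent to $z$. Suppose that $\epsilon=1$, and let $\beta_{k+1}=-\delta$, $\gamma$, $s_\gamma\delta$ be the first three roots of the string from $\beta_{k+1}$ to $\beta_0$. Then $(vs_\gamma)^J$ is special. But $vs_\gamma s_\delta w_J$ has length $\ell(w)-2$ by the proof of Lemma \ref{L:cover}(3), contrary to Lemma \ref{L:special}. So $\epsilon=0$. Since $K$ is a tree and $K'\cong J'$ is connected, Lemma \ref{L:eps} gives $\deg_Ss=1$. Thus $S$ is a path and $\nu_k=s$.

If $k=1$, then $K=J$ and $v=as$. The element $e$ is special, so $a$ is the longest element of $W_J\cap W^{J'}$. Then $w^{-1}=b^{-1}s\,w_0(J)$, which is a chain by Lemma \ref{L:chain}.

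Suppose that $k\geq2$, so that $\Pi_{k-1}$ is inner and $S_{k-1}=J$. If $m_{sz}=3$, then $\gamma_{k-1}=\delta_0+\alpha_s$. The only root of $M'$ on one side of the hyperplane containing $\Pi_{k-1}\cup\Phi_{J'}$ is $\alpha_s$. So if $\gamma_{k-1}$ were interior to a string of $M'$, its neighbours would be $\alpha_s$ and $\delta_0$. But $\delta_0\notin M'$. The claim now contradicts $(\gamma_{k-1},\delta_0)=1$.

If $m_{sz}\geq4$, then $W$ is infinite. As $\eta_{k-1}=\eta_{k+1}$, Lemma \ref{L:convex} gives $\eta_0>\eta_{k+1}$. If $w_0(J)$ commuted with $z$, the $t_i$ would alternate between $s$ and $z$, and this would be impossible. So $J$ has type $I_2(m)$ with $m\geq5$ odd, and $S_{k-2}=\{s,z\}=S_0$. Lemma \ref{L:convex} forces $k=2$, which contradicts Lemma \ref{L:odd}.
\end{proof}

We turn to the second step. \emph{From now on ${}_Kw=w_0(K)$ and $w_J=w_0(J)$.} Then $w=vw_0(J)$, and Lemma \ref{L:BH} applies to $v=\nu_0\nu_1\cdots\nu_k$, where $\nu_0=a$. So $N(v)$ consists of all roots of $\Phi^+\setminus\Phi_J$ up to a certain slope, and is stable under $W_{J'}$. Also $\beta_0=\gamma_0$ and $\beta_{k+1}=\gamma_{k+1}$.

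For $y\leq w$, put $\Lambda(y)=\{h\in W_J: yhs\leq w\}$. This is a combinatorial version of the variety of lines through a point of a Schubert variety, as used in \cite{HM13}. If $y\in W^J$, then $ys$ is minimal in its coset of the saturated subgroup $sW_Js$. So $\Lambda(y)$ is the lower interval of a palindromic element of $W_J$. We have
$$\Lambda(v)=\{h\in W_J:h\alpha_s\in N(v)\},$$
and $\Lambda(v)\neq W_J$ because $ws>w$.

\begin{lemma}\label{L:string}
There is $\delta\in\Phi_J^+\setminus\Phi_{J'}$ such that the string of $M$ through $\alpha_s$ and $-\delta$ has at least three roots and is not full.
\end{lemma}

\begin{proof}
The string is full when $\delta\in\Phi_{J'}^+$. So suppose that for every $\delta\in\Phi_J^+$ it is full or has two roots, and let $D$ be its plane. The number of roots in the string is the degree of $v$ in $[e,w]\cap vD$. If the string is full, then $vD\subseteq[e,w]$, so $s_\delta$ lies in both $\Lambda(v)$ and $\Lambda(vs)$. If not, then $s$ and $s_\delta$ do not commute and $[e,w]\cap vD=\{v,vs,vs_\delta,vss_\delta\}$, so $s_\delta$ lies in neither. Thus $e$ has the same degree in $\Lambda(v)$ and $\Lambda(vs)$.

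Write $vs=yg$ with $y\in W^J$ and $g\in W_J$. Since $\Lambda(y)=g\Lambda(vs)$, the intervals $\Lambda(y)$ and $\Lambda(v)$ have the same length. If $h\in\Lambda(v)$ and $g'\leq g$, then $yg'h\leq vh$ and $vhs<vh$, so $yg'hs\leq vh$. Hence $[e,g]\Lambda(v)\subseteq\Lambda(y)$. It follows that $\Lambda(y)=\Lambda(v)$, and that this set is stable under left multiplication by $S(g)$.

By Lemma \ref{L:slope} and the $W_{J'}$-stability of $N(v)$, some $\delta\in\Phi_J^+\setminus\Phi_{J'}$ has $s\delta\in N(v)$. Then $\delta\in N(g)$, so $z\in S(g)$. As $\Lambda(v)$ is also stable under $W_{J'}$, it equals $W_J$, a contradiction.
\end{proof}

The next construction lets us use the induction hypothesis. Let $L\subseteq V_{J'}$ be spanned by roots, with $1\leq\dim L\leq n-3$, and let $\delta\in\Phi_J^+\setminus\Phi_{J'}$. Let $W_1$ be generated by the reflections with roots in $L+\R\delta$, and put $W'=\langle W_1,s\rangle$. This is a standard parabolic subgroup of the group attached to the subspace $L+\R\delta+\R\alpha_s$, so it is saturated. Its simple roots are $\alpha_s$, the simple roots $\Delta_L$ of $\Phi\cap L$, and one more root.

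Let $\Phi'$ be the root system of $W'$, and let $v'\in W'$ have inversion set $N(v)\cap\Phi'$. This set is stable under the reflections in $\Delta_L$, so $v'$ sends $\Delta_L$ to simple roots of $W'$. Lemma \ref{L:BH} gives $v'=\nu_0'\cdots\nu'_{k'}$, with one factor for each slope in $N(v)\cap\Phi'$. Put $x'=\nu_1'\cdots\nu_{k'}'$.

\begin{lemma}\label{L:induct}
Suppose that $\Delta_L\cup\{\alpha_s\}$ is connected, that $k'\geq1$, and that some positive root of $\Phi'\setminus\Phi_J$ is not in $N(v)$. Then either $x'$ has no repeated letter, or $W'$ has affine type $A$ and $x'$ has a unique reduced word.
\end{lemma}

\begin{proof}
Let $u$ be the longest element of $W_1$. Then $vu$ is the top of $[e,w]\cap vW'$, so $w'=v'u$ is palindromic. The hypotheses show that $v'$ has full support and that $w'$ is not a longest element. By Lemma \ref{L:isprime} and induction, $w'$ is basic of type (2), (3) or (4). Each descent set of $w'$ omits exactly one generator, and $x'$ is the minimal element of the corresponding double coset. The conclusion is now clear in types (3) and (4).

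In type (2), we may invert $w'$ if necessary and use the notation of Definition \ref{D:basic}. Let $s_j$ be the generator which is not a left descent. Then $x'$ is a suffix of the listed word and begins with $s_j$. Suppose that it has a repeated letter. Then $m_{s_{n-1}s_n}\geq4$, and stability of $[e,w']$ under $s_1,\ldots,s_{j-1}$ gives $s_1\cdots s_n\cdots s_1\leq w'$. The only reduced word of this element contains $s_1$ twice, whereas $w'$ has a reduced word containing it once. This is a contradiction.
\end{proof}

Let $\mathsf h$ be the Coxeter number of $W_J$.

\begin{lemma}\label{L:coxeter}
If $r=s$, then $\mathsf h$ divides $\ell(v)$.
\end{lemma}

\begin{proof}
We have $P_v^J=\sum_yq^{\ell(y)}P_J/P_{J\cap yJy^{-1}}$, summed over the minimal elements $y$ of the double cosets of $W_J$ in $[e,w]$. If $y\neq e$ and $yJy^{-1}=J$, then $N(y)=\Phi^+\setminus\Phi_J$, and $w$ would be the longest element. Every degree of a proper parabolic subgroup of $W_J$ is less than $\mathsf h$. So all terms with $y\neq e$ vanish at a primitive $\mathsf h$-th root of unity $\omega$, and $P_v^J(\omega)=P_v^J(\omega^{-1})=1$. Since $P_v^J$ is palindromic, $\omega^{\ell(v)}=1$.
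\end{proof}

Suppose that $W$ has type $\tilde A_{n-1}$. Each $S_i$ has type $A_{n-1}$, and deleting its marked vertex leaves a copy of $J'$. So all pages have the same type, and $\epsilon=1$ by Lemma \ref{L:convex}. By Lemma \ref{L:eps}, $z$ is adjacent to $s$. Then $v=\nu_0\cdots\nu_k$ runs around the cycle, and $w$ is a spiral.

We exclude this case from now on. Thus, if $W$ is infinite,
\begin{equation}\label{E:strict}
\eta_i<\max(\eta_0,\eta_{k+1})\qquad\text{for }1\leq i\leq k.
\end{equation}

If $W$ is finite, then it is not simply laced, by Lemma \ref{L:string}, and $J'$ is connected, by Lemma \ref{L:eps}. Iterating the rule in Lemma \ref{L:BH}(1) gives the following cyclic sequences for the cardinalities of pages.
\begin{equation}\label{E:table}
\begin{array}{c|l}
B_n&(2n-3,\,1,\,2n-3,\,1)\ \text{ or }\ (\tbinom n2,\,n-1,\,1,\,n-1)\\[2pt]
F_4&(5,5,5,5)\ \text{ or }\ (6,1,6,1,6,1)\\[2pt]
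H_3&(4,2,1,2,4,1)\\[2pt]
H_4&(10,1)\text{ repeated five times, or }(12,3,1,3)\text{ repeated three times}
\end{array}
\end{equation}
Each has sum $|\Phi^+\setminus\Phi_{J'}|$. So $(|\Pi_0|,\ldots,|\Pi_{k+1}|)$ is a proper cyclic segment of one of them. Its ends exceed $1$ because $K$ and $J$ are connected, and $\ell(v)$ is the sum of all its terms but the last.

Call a page \emph{linear} if the component of its marked vertex is a path with labels $3$ ending at that vertex. In \eqref{E:table}, these are the pages of cardinality $1$ or $n-1$.

\begin{prop}\label{P:linear}
The pages $\Pi_1$ and $\Pi_k$ are linear.
\end{prop}

\begin{proof}
By symmetry it suffices to treat $\Pi_k$. Suppose that it is not linear.

First let $n=3$. Then $S_k$ and $J$ have types $I_2(m)$ and $I_2(m')$, with $m\geq4$. If $W$ is infinite, then $m$ is even by Lemma \ref{L:odd}, so $S_{k-1}=J$. By \eqref{E:strict}, $m'>m$ and $k=1$. Then $\ell(v)=m+m'-2$ is not divisible by $\mathsf h=m'$, contrary to Lemma \ref{L:coxeter}.

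If $W$ is finite, the possible segments are $(2,3,2)$, $(2,4,1,4,2)$ and $(4,1,4,2)$. The first two contradict Lemma \ref{L:coxeter}, as $\mathsf h=3$. In the third, $k=2$, and \eqref{E:rec} shows that $\gamma_0$ has coordinates $(\chi_5,1)$. So does the dominant root $s_{\gamma_2}\alpha_z=\chi_5\gamma_2-\gamma_3$, which must therefore be $\gamma_0$. Then $\epsilon=1$, contrary to Lemma \ref{L:eps}.

Now let $n\geq4$. There is a path $s=c_0,\ldots,c_j$ in $S_k$ with labels $3$, such that either $c_j$ has a neighbour $c$ with label $m\geq4$, or $c_j$ has two further neighbours $c,c'$ with labels $3$. Put $\alpha=c_1\cdots c_j\alpha_c$ and $\alpha'=c_1\cdots c_j\alpha_{c'}$. In the first case let $L=\R\alpha$, so that $\Delta_L\cup\{\alpha_s\}$ has type $I_2(m)$. In the second let $L=\R\alpha+\R\alpha'$, so that it has type $A_3$ with $\alpha_s$ in the middle.

If $\dim L\leq n-3$, then Lemma \ref{L:induct} applies, with $\delta$ taken from Lemma \ref{L:string}. In the first case, $\nu'_{k'}$ contains $s$ twice and $W'$ has a label at least $4$. In the second, $\nu'_{k'}=s\,s_\alpha s_{\alpha'}s$ has a repeated letter and two reduced words. Both contradict the lemma.

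There remains the case where $n=4$ and $S_k$ has type $A_3$ with $s$ in the middle. Since $J$ is connected, $z$ is adjacent to both vertices of $J'$. So $W$ is infinite and the $t_i$ alternate between $s$ and $z$. By \eqref{E:strict}, $J$ has type $B_3$ or $H_3$, and $k=1$. Then $(\ell(v),\mathsf h)$ is $(11,6)$ or $(17,10)$, contrary to Lemma \ref{L:coxeter}.
\end{proof}

For the last step, suppose first that $W$ is finite and $k\geq2$. Up to reversal, the segments of \eqref{E:table} allowed by Proposition \ref{P:linear} are as follows.
\begin{itemize}
\item The segments $(2,1,2,4)$ and $(3,1,3,12)$. These give elements of type (3c).
\item Segments with $r=s$. Here $(\ell(v),\mathsf h)$ is $(14,6)$ in $F_4$ and $(9,5)$ in $H_3$. In $H_4$, either $\mathsf h=10$ and $\ell(v)\in\{19,22,33,38,44\}$, or $\mathsf h=4$ and $\ell(v)\in\{23,42\}$. All of these contradict Lemma \ref{L:coxeter}.
\item The segment $(12,3,1,3,12,3,1,3)$ in $H_4$.
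\end{itemize}
In the last case $S$ is a path $s,z,c,c'$ with $m_{sz}=5$. Take $L=\R\alpha_c$ and $\delta=\alpha_z$, so that $W'$ has type $H_3$. It has five slopes, carrying $1,2,4,1,4$ roots in increasing order. The root with the fourth slope is $\chi_5^2\alpha_s+2\chi_5\alpha_z+\chi_5\alpha_c$, which pairs to $-\chi_5$ with $\alpha_{c'}$. Thus none of the last three slopes belongs to a simply laced page of $W$, and they are the three slopes which carry $12$ roots of $W$. Exactly two of these occur in $N(v)$. So $x'$ has length $1+2+4$ in a group of rank $3$, contrary to Lemma \ref{L:induct}.

We may now assume that $k=1$ or $W$ is infinite. Inverting $w$ if necessary, we also assume that $\eta_0\leq\eta_{k+1}$. If $W$ is infinite, then \eqref{E:strict} shows that
\begin{equation}\label{E:norepeat}
\text{no inner page has the same type as }\Pi_{k+1}.
\end{equation}
By Proposition \ref{P:linear}, the component of $s$ in $S\setminus\{z\}$ is a path $c_1,\ldots,c_d=s$ with labels $3$. Thus $\nu_k=c_1\cdots c_d$, $t_{k-1}=c_1$ and $\gamma_k=\alpha_{c_1}+\cdots+\alpha_{c_d}$. Put $R=S\setminus\{c_1,\ldots,c_d,z\}$. There are three cases.

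\medskip
\emph{Case 1: $d=1$.} The pages $\Pi_{k-1}$ and $\Pi_{k+1}$ have the same type, so $k=1$. Then $v=as$ and $P_v^J=1+qP_a^{J'}$. Both $P_v^J$ and $P_a^{J'}=P_J/P_{J'}$ are palindromic, which forces $P_a^{J'}=[\ell(a)+1]$. By Lemma \ref{L:chain}, $w$ is a chain.

\medskip
\emph{Case 2: $d\geq2$, and $z$ is adjacent to exactly one $c_j$.} Since $J$ is connected, $j<d$. So $S$ is a tree, and $R=\emptyset$ by Lemma \ref{L:eps}. Put $m=m_{zc_j}$.

Suppose that $m=3$. By Lemma \ref{L:slope}, $N(v)$ contains a root of slope at least $1$, and hence contains $z\gamma_k$. So $zc_1\cdots c_{d-1}\in\Lambda(v)$. The interval $\Lambda(v)$ is stable under right multiplication by $J\setminus\{c_{d-1}\}$, so its top element is prime with support $J$, by Lemma \ref{L:isprime}. In a finite simply laced group, every prime basic element is a longest element. By induction $\Lambda(v)=W_J$, a contradiction. Hence $m\geq4$.

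Suppose that $j>1$. The spherical graphs $J$ and $S_{k-1}$ must be paths, so $j=2$, $d=3$ and $m\in\{4,5\}$. By \eqref{E:norepeat}, $k=1$, and $w$ has type (3b).

Suppose that $j=1$. The sequence $t_{k+1},t_k,\ldots$ begins $s,z,c_1,z,s$. We have $k\geq2$ because $K$ is connected. So $W$ is infinite, and $k\leq3$ by \eqref{E:norepeat}. As $J$ is spherical, either $d=2$ and $m\geq6$, or $d=4$ and $m=5$. If $k=3$, then $r=s$ and $(\ell(v),\mathsf h)$ is $(m+4,m)$ or $(63,30)$, contrary to Lemma \ref{L:coxeter}. So $k=2$ and $x=zc_1\cdots c_d$. Thus $w$ has type (3c).

\medskip
\emph{Case 3: $z$ is adjacent to at least two of the $c_j$.} The graphs $S\setminus\{c_1\}$ and $S\setminus\{c_d\}$ have no cycles, so these neighbours are exactly $c_1$ and $c_d$. In particular, $W$ is infinite, and $n\geq4$ since $S$ is not a triangle.

If $k=1$, then \eqref{E:twocoset} holds with $Q=P_{R\cup\{z\}}/P_R$. Both $Q$ and $[d]+q^dQ$ are palindromic, which forces $Q$ to be a $q$-integer. The graph $R\cup\{z\}$ is connected. From the degrees of the finite Coxeter groups, the pair $(R\cup\{z\},R)$ has type $(A_f,A_{f-1})$, $(B_f,B_{f-1})$ or $(I_2(m),A_1)$. So $w$ has type (3a).

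It remains to exclude $k\geq2$. Put $m=m_{zc_d}$, $m'=m_{zc_1}$ and $\chi=\chi_m+\chi_{m'}$, so that $\kappa_k=\chi$. The types of $\Pi_{k-1}$ and $\Pi_{k+1}$ differ only in these two labels. Hence there are $A>0$ and $B\geq0$ with
$$\eta_{k-1}^2=\chi_m^2A+B,\qquad\eta_{k+1}^2=\chi_{m'}^2A+B.$$
It follows that $\eta_{k+1}\leq\chi_{m'}\eta_{k-1}$, and \eqref{E:strict} gives $m'>m$. So $m'\geq4$, and $J$ and $S_{k-1}$ are paths.

Suppose that $w_0(S_{k-1})$ commutes with $z$. Then $\Pi_{k-1}$ is not linear, so $k\neq2$. The sequence $t_{k+1},t_k,\ldots$ begins $s,z,c_1,z,s$, so $k=3$ by \eqref{E:norepeat}. We have $\kappa_1=\kappa_3=\chi$ and $\kappa_2\geq(zc_d\cdots c_2\alpha_{c_1})[z]=\chi$. By \eqref{E:rec}, $\bar\gamma_0+\bar\gamma_4=(\chi\kappa_2-2)\bar\gamma_2$, so \eqref{E:convex} gives
$$(\chi^2-2)\,\eta_2\leq\eta_0+\eta_4\leq2\chi_{m'}\eta_2.$$
This is impossible, since $\chi^2-2\geq\chi_{m'}^2+2\chi_{m'}-1>2\chi_{m'}$.

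Suppose finally that $w_0(S_{k-1})$ does not commute with $z$. Then $S_{k-1}$ has type $A_{n-1}$, and $m=3$. Since $S_{k-2}$ is spherical, $t_{k-2}$ lies on the cycle, so $t_{k-2}=c_j$ with $j=|R|+2$. The graph $S_{k-2}$ contains the label $m'$, so it is a path. Hence $R=\emptyset$ or $j=d$. In either case $\Pi_{k-2}$ has the same type as $\Pi_{k+1}$, so $k=2$. As $\Pi_1$ is linear, $R=\emptyset$. Then $\kappa_1=\kappa_2=\chi$, and $\gamma_2,\gamma_1,\gamma_0$ have coordinates
$$(1,0),\qquad(\chi,1),\qquad(\chi^2-1,\chi).$$
Take $L=\R(\alpha_{c_1}+\cdots+\alpha_{c_{d-1}})$ and $\delta=\alpha_z$. The graph of $W'$ is a triangle with labels $3,3,m'$. Its roots $\gamma_2$, $s_{\gamma_2}\alpha_z$ and $s_{\gamma_2}z\gamma_2$ have the coordinates just listed, so $k'=2$. Each $\nu_i'$ has length at least $2$, so $x'$ has a repeated letter. This contradicts Lemma \ref{L:induct}, and Theorem \ref{T:prime} is proved.\hfill$\Box$

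\end{document}
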